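\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\lr}{\rightarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
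\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}

\begin{document}

\title{Unobstructed curves in Fano threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove that every unobstructed curve in $\PP^3$, or in any smooth threefold with very ample anticanonical class, is a flat limit of local complete intersections. More precisely, along each component of the Hilbert scheme, the excess dimension of the tangent space bounds the complete intersection defect of the general curve. In particular, a component whose general curve has an embedded point is always non-reduced. We obtain parallel results for the moduli spaces of Gieseker and Simpson. The proof compares Tyurin's Lagrangian restriction to a K3 surface with the dimensions of punctual Quot schemes.
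\end{abstract}

\maketitle

\section{Introduction and results}
All schemes are defined over $\CC$.

\subsection{Related works and the results}
Hilbert schemes of curves on a Fano threefold $X$ are well understood in low degree. Write $\bH_d(X)$ for the Hilbert scheme with Hilbert polynomial $dm+1$. For the quintic del Pezzo threefold $X_5$, it is a projective space or a Grassmannian when $d\leq 3$ (\cite{FN89, San14}), and Chung--Kim--Kim \cite{CKK25} showed that $\bH_4(X_5)$ is a Grassmannian bundle over $\PP^2$. Their proof handles three matters separately: it computes tangent spaces, it excludes curves which are not Cohen--Macaulay (CM), and it bounds the families of multiple curves.

All three are real difficulties in general. In $\PP^3$, there are components whose general member is a multiple line of embedding dimension three everywhere (\cite{NS03}), and components whose general member has an embedded point (\cite{CN12}). There are also generically non-reduced components. The first is due to Mumford \cite{Mum62}. Further families were found by studying special curves, for instance extremal curves \cite{MDP96}, curves on del Pezzo surfaces in a threefold \cite{MN09}, and multiple curves on smooth surfaces \cite{Dan16}.

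We show that the first matter controls the local structure of the general curve, in every degree and genus. For a module $M$ over a local ring, $\mu(M)$ denotes its minimal number of generators.

\begin{theorem}\label{thm:hilb}
Let $X$ be a smooth projective threefold with $-K_X$ very ample. Let $\cH$ be an irreducible component of the Hilbert scheme of subschemes of dimension $\leq 1$ in $X$, and let $C$ be its general member. Then, for every point $p\in C$,
\[
\mu(I_{C,p})-\codim_p C\ \leq\ \dim T_{[C]}\Hilb(X)-\dim \cH .
\]
If $\Hilb(X)$ is generically reduced along $\cH$, then
\begin{enumerate}
\item $C$ is the disjoint union of a local complete intersection curve and a set of reduced points (either may be empty);
\item $C$ has embedding dimension $\leq 2$ outside a finite set, and near each of its points it lies on a surface of multiplicity $\leq 2$.
\end{enumerate}
\end{theorem}

Thus a curve which is \emph{unobstructed}, that is, a smooth point of $\Hilb(X)$, is a flat limit of local complete intersections. In particular, all its embedded points can be removed by a deformation. Conversely, any component whose general member is not a local complete intersection is non-reduced, and no computation of tangent spaces is needed to see this. This applies to the components of \cite{NS03} and \cite{CN12} above. It also shows that $\bH_d(X_5)$ is non-reduced for all $d\geq 14$ (Proposition \ref{pro:x5}). The theorem fails in $\PP^4$ and on weak Fano threefolds (Example \ref{ex:sharp}).

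The same method applies to Simpson's compactification of the space of curves and to sheaves of higher rank. We call $p$ a \emph{punctual singularity} of a torsion-free sheaf $F$ of rank $r$ if $F_p^{\vee\vee}$ is free and $F_p^{\vee\vee}/F_p$ is non-zero of finite length. It is \emph{simple} if the length is one, that is, $F_p\cong \fm_p\oplus\cO_{X,p}^{r-1}$.

\begin{theorem}\label{thm:sheaf}
Let $X$ be as above. Let $F$ be the general member of an irreducible component $\cM$ of a moduli space of stable sheaves on $X$, and put $e=\dim\Ext^1(F,F)-\dim\cM$.
\begin{enumerate}
\item Suppose that $F$ has rank $r>0$. Then $\mu(F_p)\leq r+e+2$ at punctual singularities, and $\mu(F_p)\leq r+e+1$ at all other points. If $e=0$, every punctual singularity is simple.
\item Suppose that $F$ has dimension one. Then $\mu(F_p)\leq e+1$ for all $p$. If $e=0$, then $F$ is a line bundle on a local complete intersection curve.
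\end{enumerate}
\end{theorem}

Here $e=0$ exactly when the moduli space is generically reduced along $\cM$. Components on $\PP^3$ whose general sheaf has punctual or one-dimensional singularities are constructed in \cite{JMT17}.

Our starting point is Tyurin's observation that the restriction of sheaves to an anticanonical K3 surface $S$ is Lagrangian (\cite{Tyu90}; see \cite{Bea19} for bundles and \cite{IM07} for smooth curves). We use it on the level of tangent spaces, for a surface $S$ passing through a singular point $p$ of the sheaf. Along the component, this singularity persists, so the finite length modules which it cuts out on $S$ stay concentrated at one point. By the dimension estimates of Brian\c{c}on, Iarrobino and Ellingsrud--Lehn, such families are too small to be Lagrangian, and the deficit grows with the number of generators. The motion of $p$ supplies at most three of the missing directions. The others must be tangent to the moduli scheme without being tangent to its reduction (Proposition \ref{pro:key}).

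\subsection{Stream of the paper}
Section \ref{sec:mod} collects facts on modules of finite length on a surface. In Section \ref{sec:res}, we restrict to an anticanonical surface and prove the key inequality. In Section \ref{sec:gen}, we deduce the two theorems. Section \ref{sec:app} contains applications to $\PP^3$ and $X_5$, and examples showing the limits of the statements.

\section{Modules of finite length on a surface}\label{sec:mod}
In this section, $S$ is a K3 surface, $p\in S$, and $R=\widehat{\cO}_{S,p}=\CC[[x,y]]$ with maximal ideal $\fm$. For an $R$-module $M$ of finite length, $\ell(M)$ is its length and $s(M)$ is the dimension of its socle. We call $M\neq 0$ \emph{curvilinear} if $M\cong R/J$ with $J\not\subset\fm^2$, or equivalently if $\fm^{\ell(M)-1}M\neq 0$. Since $\mathrm{Tor}_2^R(M,\CC)$ is the socle of $M$, the kernel $N$ of a surjection $R^r\lr M$ satisfies
\begin{equation}\label{eq:gen}
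\mu(N)=r+s(M).
\end{equation}

\subsection{The symplectic form}
Fix an isomorphism $\rH^2(\cO_S)\cong\CC$. For $G\in D^b(S)$, Serre duality gives a symplectic form
\[
\omega_G(a,b)=\tr(a\circ b)
\]
on $\Ext^1(G,G)$. We have $\omega_{G[-1]}=-\omega_G$, and $\tr(f\circ g)=\tr(g\circ f)$ whenever $f$ has degree zero.

For an $R$-module $M$, let $\theta_x,\theta_y\in\Ext^1_R(M,M)$ be the first order deformations given by the substitutions $x\mapsto x+\epsilon$ and $y\mapsto y+\epsilon$. If $d$ is the differential of a free resolution of $M$, they are represented by $\partial_xd$ and $\partial_yd$.

\begin{lemma}\label{lem:trans}
There is a constant $c\neq0$ such that $\omega_M(\theta_x,\theta_y)=c\,\ell(M)$ for every $M$ of finite length.
\end{lemma}
\begin{proof}
For $M=\CC$, the classes $\theta_x,\theta_y$ form a basis of $\Ext^1(\CC,\CC)$, so their pairing $c$ is non-zero. In general, a composition series gives a filtered free resolution of $M$ whose $\ell(M)$ graded pieces are Koszul resolutions of $\CC$. The complex of filtered endomorphisms has cohomology of finite length, so its cohomology equals its local cohomology. On this complex, the trace with values in $\rH^2_\fm(R)\lr\rH^2(\cO_S)$ is the sum of the traces of the diagonal blocks. The map $\partial_xd\circ\partial_yd$ is filtered, and each diagonal block contributes $c$.
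\end{proof}

\subsection{Families supported at one point}
Let $\cN_n$ be the variety of commuting pairs of nilpotent $n\times n$ matrices. For $M$ of length $n$, let $\Sigma(M)\subset\cN_n$ be the locally closed set of pairs defining a module with the same Hilbert--Samuel function and the same socle dimension as $M$. We define the \emph{deficit} of $M$ by
\[
\delta(M)=n^2-\dim\Sigma(M),\qquad \delta(0)=0.
\]

\begin{lemma}\label{lem:def}
Let $M\neq0$ be of finite length.
\begin{enumerate}
\item $\delta(M)\geq\max\{\mu(M),s(M)\}$.
\item If $M$ is not curvilinear, then $\delta(M)\geq\max\{\mu(M),s(M)\}+1$.
\item If $M=R/J$ with $J\subset\fm^\nu$, then $\delta(M)\geq\nu$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $k\geq\mu(M)$. A pair in $\cN_n$ together with $k$ generating vectors is the same as a length $n$ quotient of $R^k$ with a basis. Hence the locus in $\Quot(R^k,n)$ corresponding to $\Sigma(M)$ has dimension $kn-\delta(M)$.

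By Ellingsrud--Lehn \cite[Section 3]{EL99}, $\Quot(R^k,n)$ is irreducible of dimension $kn-1$, and the quotients with socle dimension $s$ have codimension at least $2(s-1)$. Thus $\delta(M)\geq 2s(M)-1$. Transposition of matrices exchanges $s$ and $\mu$, so also $\delta(M)\geq2\mu(M)-1$. Curvilinear quotients form a non-empty open set, so $\delta(M)\geq2$ if $M$ is not curvilinear. This proves (1) and (2).

Suppose that $J$ has order exactly $\nu$, and let $(t_j)$ be the Hilbert function of the associated graded ring of $R/J$. The integers $e_j=t_{j-1}-t_j$, $j\geq\nu$, are non-negative with sum $\nu$. The ideals with this Hilbert function form a family of dimension $n-\sum e_j(e_j+1)/2\leq n-\nu$ (\cite[Theorem 2.12]{Iar77}, \cite[Th\'eor\`eme III.3.1]{Bri77}). This proves (3).
\end{proof}

\begin{lemma}\label{lem:rank}
Consider a flat family of finite length $R$-modules over a smooth variety $U$, with constant Hilbert--Samuel function and constant socle dimension. If $M$ is the fiber at $u\in U$, the Kodaira--Spencer map $T_uU\lr\Ext^1(M,M)$ has rank at most
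\[
\tfrac12\dim\Ext^1(M,M)-\delta(M).
\]
\end{lemma}
\begin{proof}
A choice of bases near $u$, followed by conjugation, gives a morphism $\mathrm{GL}_n\times U\lr \End(\CC^n)^2$ with image in $\Sigma(M)$. By generic smoothness and semicontinuity, its differential has rank at most $n^2-\delta(M)$ everywhere. At $(1,u)$, the image of the differential contains the tangent space of the orbit, of dimension $n^2-\dim\End(M)$, and the quotient is the image of the Kodaira--Spencer map. So the rank is at most $\dim\End(M)-\delta(M)$. Finally, $\dim\Ext^1(M,M)=2\dim\End(M)$ by Serre duality and $\chi(M,M)=0$.
\end{proof}

\section{Restriction to an anticanonical surface}\label{sec:res}
From now on, $-K_X$ is very ample. In this section, $F$ is a coherent sheaf on $X$ which is torsion-free or pure of dimension one. The locus $\Sing F$ where $F$ is not locally free has dimension $\leq1$.

A \emph{test surface} for $(F,p)$ is a smooth surface $S\in|-K_X|$ through $p$ which meets $\Sing F$ in a finite set. A general anticanonical divisor through $p$ has this property by Bertini's theorem. The equation of $S$ is a non-zero-divisor on $F$, so $G=F|_S$ is also the derived restriction. We define modules $P$ and $Q$ of finite length by the exact sequence
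\begin{equation}\label{eq:PQ}
0\lr P\lr G_p\lr G_p^{\vee\vee}\lr Q\lr0 .
\end{equation}
If $F=I_C$, then $Q=\cO_{C\cap S,p}$. If $F$ has dimension one, then $P=G_p$ and $Q=0$.

\subsection{The Lagrangian subspace}
The following is the linear form of Tyurin's observation. It needs no vanishing of obstruction spaces.

\begin{lemma}\label{lem:lag}
The image of the restriction map $\rho:\Ext^1_X(F,F)\lr\Ext^1_S(G,G)$ is Lagrangian.
\end{lemma}
\begin{proof}
Tensoring $0\lr K_X\lr\cO_X\lr\cO_S\lr0$ with $\cE=R\cH om(F,F)$ gives an exact sequence
\[
\Ext^1_X(F,F)\stackrel{\rho}{\longrightarrow}\Ext^1_S(G,G)\stackrel{\partial}{\longrightarrow}\Ext^2_X(F,F\otimes K_X).
\]
A class $a\in\Ext^1_X(F,F)$ defines a morphism $\tr(-\circ a):\cE\lr\cO_X[1]$. By naturality of the connecting map,
\[
\tr(\partial b\circ a)=\pm\,\partial\tr(b\circ\rho(a))\in\rH^3(K_X)
\]
for all $b\in\Ext^1_S(G,G)$. The map $\partial:\rH^2(\cO_S)\lr\rH^3(K_X)$ is an isomorphism. By Serre duality on $X$, we conclude that $\im\rho=\ker\partial=(\im\rho)^\perp$.
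\end{proof}

\subsection{Localization at a point}
Let $G'$ be the sheaf which equals $G^{\vee\vee}$ near $p$ and $G$ away from $p$. It is locally free near $p$. Let $T$ be the complex $[G\lr G']$ in degrees $0$ and $1$. There are exact triangles
\[
T\stackrel{j}{\longrightarrow}G\longrightarrow G',\qquad
P\stackrel{\iota}{\longrightarrow}T\stackrel{\pi}{\longrightarrow}Q[-1].
\]
Since $T$ is supported at $p$, morphisms to or from $T$ may be computed over $R=\widehat\cO_{S,p}$. Put
\[
V_p=\Ext^1_R(\widehat G_p,\widehat G_p),\qquad
W=\Ext^1(P,P)\oplus\Ext^1(Q[-1],Q[-1]),
\]
and equip $W$ with the symplectic form $\omega=\omega_P\oplus\omega_{Q[-1]}$. We say that $a\in V_p$ \emph{induces} $(a_P,a_Q)\in W$ if there exists $a_T\in\Ext^1(T,T)$ with
\[
a\,j=j\,a_T,\qquad a_T\,\iota=\iota\,a_P,\qquad \pi\,a_T=a_Q\,\pi .
\]
For example, a first order deformation of the whole sequence \eqref{eq:PQ}, with all four terms flat over $\CC[\epsilon]$, deforms $T$, $j$, $\iota$ and $\pi$. In that case the class of the deformation of $\widehat G_p$ induces the classes of the deformations of $P$ and $Q$. We use the same letter for a class in $\Ext^1_S(G,G)$ and for its image in $V_p$.

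\begin{lemma}\label{lem:loc}
There is a bilinear pairing $\langle\ ,\ \rangle:W\times V_p\lr\CC$ with the following properties.
\begin{enumerate}
\item If $a$ induces $\bar a$, then $\langle b,a\rangle=\omega(b,\bar a)$ for all $b\in W$.
\item The subspace $W_0=\{b\in W\mid\langle b,\im\rho\rangle=0\}$ is isotropic.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $b=(b_P,b_Q)\in W$. Since $\Ext^3_R(Q,P)=0$, there are morphisms $\beta:T\lr P[1]$ and $\gamma:Q[-1]\lr T[1]$ with $\beta\iota=b_P$ and $\pi\gamma=b_Q$. The class $b_T=\iota\beta+\gamma\pi$ satisfies $b_T\iota=\iota b_P$ and $\pi b_T=b_Q\pi$, because $\pi\iota=0$. Next, $\Ext^2(G',T)=0$, since $G'$ is locally free near $p$ and $T$ has cohomology of finite length in degrees $\leq1$. Hence there is a morphism
\[
\alpha_b:G\lr T[1]\quad\text{with}\quad\alpha_b\,j=b_T .
\]
We make these choices linearly in $b$, and define $\langle b,a\rangle=\tr(\alpha_b\,a\,j)$. This is the trace of an element of $\Ext^2(T,T)$.

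(1) If $a$ induces $(a_P,a_Q)$, then
\[
\langle b,a\rangle=\tr(b_Ta_T)=\tr(\beta a_T\iota)+\tr(\gamma a_Q\pi)=\tr(b_Pa_P)+\tr(b_Qa_Q).
\]

(2) The global class $w_b=j\alpha_b\in\Ext^1_S(G,G)$ induces $b$, and $\omega_G(w_b,a)=\langle b,a\rangle$ for all $a\in\Ext^1_S(G,G)$. If $b,b'\in W_0$, then $w_b$ and $w_{b'}$ lie in $(\im\rho)^\perp$, which is isotropic by Lemma \ref{lem:lag}. By (1),
\[
\omega(b,b')=\langle b,w_{b'}\rangle=\omega_G(w_b,w_{b'})=0.\qedhere
\]
\end{proof}

\subsection{The key inequality}

\begin{proposition}\label{pro:key}
Let $\cF$ be a flat family of sheaves on $X$, torsion-free or pure of dimension one, over a smooth irreducible variety $U$. Assume that the Kodaira--Spencer maps $\kappa:T_uU\lr\Ext^1(F_u,F_u)$ have corank $\leq e$. Let $p:U\lr X$ be a morphism. Then, for general $u\in U$, there is a test surface for $(F_u,p(u))$ such that
\[
\delta(P)+\delta(Q)\leq e+3 .
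\]
The right hand side can be lowered by one for each of the following conditions which holds:
\begin{enumerate}
\item[(a)] $\ell(P)\neq\ell(Q)$;
\item[(b)] $U$ has a vector field $\xi$ such that $\kappa(\xi)=0$ and $dp(\xi)$ is nowhere zero.
\end{enumerate}
\end{proposition}
\begin{proof}
We shrink $U$ freely.

\noindent\textbf{Step 1. Moving coordinates.}
Fix $u_0\in U$. Choose $\sigma_0\in\rH^0(-K_X)$ not vanishing at $p(u_0)$, and general sections $\sigma_1,\sigma_2,\sigma_3$ vanishing at $p(u_0)$. Put $t_i=\sigma_i/\sigma_0$. For $u$ near $u_0$, the functions $t_i-t_i(p(u))$ are local coordinates at $p(u)$, and
\[
S_u=\{\sigma_3=t_3(p(u))\,\sigma_0\}
\]
is a test surface for $(F_u,p(u))$. In case (b), we may also assume that $dt_3(dp(\xi))$ is nowhere zero. The first two coordinates identify each ring $\widehat\cO_{S_u,p(u)}$ with $R=\CC[[x,y]]$.

\noindent\textbf{Step 2. The modules $P$ and $Q$ in the family.}
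Let $\cS\lr U$ be the family of the surfaces $S_u$, with its section $p$, and let $\cG=\cF|_{\cS}$. The reflexive sheaf $\cG^{\vee\vee}$ is locally free outside a set of codimension $\geq3$. This set does not dominate $U$, so we may assume it is empty. The kernel and the cokernel of $\cG\lr\cG^{\vee\vee}$ have supports finite over $U$. After shrinking $U$, we obtain near the section an exact sequence
\begin{equation}\label{eq:fam}
0\lr\cP\lr\cG\lr\cG^{\vee\vee}\lr\cQ\lr0
\end{equation}
of sheaves flat over $U$, with $\cP$ and $\cQ$ supported on the section. It stays exact under base change, and its fibers are the sequences \eqref{eq:PQ}. We may also assume that Lemma \ref{lem:rank} applies to $\cP$ and $\cQ$.

\noindent\textbf{Step 3. Tangent vectors of $U$.}
Fix $u\in U$, put $F=F_u$, and write $x,y,z$ for the coordinates at $p(u)$. Let $d$ be the differential of a free resolution of the completed stalk of $F$ over $\CC[[x,y,z]]$. Restricting $\partial_xd,\partial_yd,\partial_zd$ to $z=0$ gives classes $\theta_x,\theta_y,\theta_z\in V_p$. A substitution in $x,y$ deforms the whole sequence \eqref{eq:PQ}. So $\theta_x$ and $\theta_y$ induce the classes $\bar\theta_x,\bar\theta_y\in W$ given by the same substitutions on $P$ and $Q$. By Lemma \ref{lem:trans},
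\begin{equation}\label{eq:theta}
\omega(\bar\theta_x,\bar\theta_y)=c\,(\ell(P)-\ell(Q)).
\end{equation}

Let $v\in T_uU$ and $c_i=dt_i(dp(v))$. The deformation of $F$ along $v$ has a local resolution with differential $d+\epsilon d_1$. The moving coordinates along $v$ are $(x',y',z')=(x,y,z)-\epsilon(c_1,c_2,c_3)$. Written in these coordinates, the differential is
\[
d+\epsilon\,(d_1+c_1\partial_xd+c_2\partial_yd+c_3\partial_zd).
\]
Setting $z'=0$, we see that the deformation of $\widehat G_p$ given by $\cG$ has class
\begin{equation}\label{eq:ks}
\kappa'(v)=\rho(\kappa(v))+c_1\theta_x+c_2\theta_y+c_3\theta_z\in V_p .
\end{equation}
By \eqref{eq:fam}, $\kappa'(v)$ induces the pair $\bar\kappa(v)\in W$ of Kodaira--Spencer classes of $\cP$ and $\cQ$.

\noindent\textbf{Step 4. Counting dimensions.}
Let $\dim W=2h$, and let $E\subset W$ be the span of $\bar\kappa(T_uU)$, $\bar\theta_x$ and $\bar\theta_y$. By Lemma \ref{lem:rank},
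\[
\dim E\leq h-\delta(P)-\delta(Q)+2 .
\]
Choose $a_1,\dots,a_e\in\Ext^1(F,F)$ which span the cokernel of $\kappa$, and put
\[
W_1=\{b\in E^\perp\mid\langle b,\theta_z\rangle=\langle b,\rho(a_1)\rangle=\dots=\langle b,\rho(a_e)\rangle=0\}.
\]
Then
\begin{equation}\label{eq:count}
\dim W_1\geq h+\delta(P)+\delta(Q)-e-3 .
\end{equation}
By Lemma \ref{lem:loc}(1), each $b\in E^\perp$ pairs to zero with $\theta_x$, $\theta_y$ and all $\kappa'(v)$. By \eqref{eq:ks}, each $b\in W_1$ therefore pairs to zero with the whole image of $\rho$. Thus $W_1$ is isotropic by Lemma \ref{lem:loc}(2). So $\dim W_1\leq h$, which is the required inequality.

In case (a), the orthogonal complement of $\bar\theta_x,\bar\theta_y$ is a symplectic space of dimension $2h-2$ by \eqref{eq:theta}. It contains $W_1$, so $\dim W_1\leq h-1$.

In case (b), formula \eqref{eq:ks} for $v=\xi$ expresses $\theta_z$ through $\kappa'(\xi)$, $\theta_x$ and $\theta_y$. So the condition $\langle b,\theta_z\rangle=0$ holds on all of $E^\perp$, and \eqref{eq:count} improves by one.
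\end{proof}

\section{Geometry of the general member}\label{sec:gen}
In this section, we prove the two theorems. Proposition \ref{pro:key} does not exclude an embedded point at which $Q$ is curvilinear, so we first remove such points by a direct deformation.

\subsection{Detaching points}
Let $F$ be torsion-free of rank $r$, let $p\in\Sing F$, and let $S$ be a test surface with local equation $z$. By \eqref{eq:gen} and \eqref{eq:PQ},
\begin{equation}\label{eq:mu}
\mu(F_p)=\mu(G_p)\leq r+s(Q)+\mu(P).
\end{equation}
Let $F\subset F'\subset F^{\vee\vee}$ be a sheaf of depth $\geq2$ at $p$, and put $M=F'_p/F_p$. The module $F'_p/zF'_p$ is torsion-free with double dual $G_p^{\vee\vee}$. Let $Q'$ be its cokernel in $G_p^{\vee\vee}$. The snake lemma for multiplication by $z$ gives
\begin{equation}\label{eq:snake}
P=\ker(z:M\lr M),\qquad 0\lr M/zM\lr Q\lr Q'\lr0 .
\end{equation}

\begin{lemma}\label{lem:len}
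We have $Q\neq0$ and $\ell(Q)\geq\ell(P)$. Equality holds if and only if $p$ is a punctual singularity.
\end{lemma}
\begin{proof}
Take $F'=F^{\vee\vee}$. By \eqref{eq:snake}, $\ell(Q)-\ell(P)$ is the sum of $\ell(Q')$ and the multiplicity $\ell(M/zM)-\ell(\ker z)\geq 0$. The first vanishes exactly when $F'_p$ is free, and the second exactly when $M$ has finite length. If both vanish, then $M\neq0$, so $Q=M/zM\neq0$.
\end{proof}

The next lemma is in the spirit of \cite{CN12}. Note that a torsion-free sheaf has depth one at only finitely many closed points.

\begin{lemma}\label{lem:det}
Suppose that $Q$ is curvilinear, $P\neq0$, and $p$ is not a simple punctual singularity. Then $F$ is a flat limit of torsion-free sheaves which have more points of depth one than $F$, or more simple punctual singularities than $F$.
\end{lemma}
\begin{proof}
Let $F'/F$ be the largest subsheaf of $F^{\vee\vee}/F$ supported at $p$. Then $F'$ has depth $\geq2$ at $p$. By \eqref{eq:snake}, $M\neq0$, the module $M/zM$ is curvilinear, and $Q'$ is curvilinear or zero. Hence $M\cong\cO_Z$ for a scheme $Z$ of embedding dimension $\leq2$, and $\mu(F'_p)\leq r+1$ by \eqref{eq:gen}. On an open neighborhood $X_0$ of $p$, we thus have a presentation
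\[
0\lr\cO\lr\cO^{r+1}\lr F'\lr0 .
\]
Let $n$ be the length of $Z$. All Quot schemes below are taken on $X_0$.

Since $Z$ lies on a smooth surface germ, it is smoothable (\cite{Fog68}), so $\Hilb^n(X_0)$ has dimension $\geq3n$ at $[Z]$. One component of $\cO^{r+1}\lr\cO_Z$ is surjective. Near this quotient, $\Quot(\cO^{r+1},n)$ is therefore a vector bundle of rank $rn$ over $\Hilb^n(X_0)$. The subscheme $\Quot(F',n)$ is cut out by $n$ equations. Hence
\[
\dim_{[F'\lr\cO_Z]}\Quot(F',n)\geq(r+2)n .
\]

All nearby quotients have the form $\cO_{Z'}$, with $Z'$ of embedding dimension $\leq2$. We count those supported at a single point $q$. For fixed $q$, each $Z'$ is a limit of curvilinear schemes at $q$ (\cite{Bri77}), so it depends on at most $2n-2$ parameters. The quotient map depends on at most $(\mu(F'_q)-1)n$ further parameters. If $q\in\Sing F'$, the total is at most
\[
1+(2n-2)+rn=(r+2)n-1 .
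\]
If $q\notin\Sing F'$, it is at most
\[
3+(2n-2)+(r-1)n=(r+2)n-(n-1).
\]
Thus $F'\lr\cO_Z$ is a limit of quotients supported at two or more points, or else $n=1$ and it is a limit of quotients supported outside $\Sing F'$. The kernels of these quotients are the required sheaves.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sheaf}}
Take a smooth irreducible variety $U$, \'etale over $\cM_{\mathrm{red}}$, which carries a universal family $\cF$ and avoids the other components of the moduli space. The tangent space of the moduli space at $F$ is $\Ext^1(F,F)$ (\cite[Corollary 4.5.2]{HL10}). So, after shrinking $U$, the Kodaira--Spencer map has corank $e$ everywhere.

In case (1), we shrink $U$ further so that $\cF^{\vee\vee}/\cF$ restricts to $F_u^{\vee\vee}/F_u$, and so that the number of points of depth one and the number of simple punctual singularities of $F_u$ are constant. Every small deformation of $F_u$ occurs in the family. Hence Lemma \ref{lem:det} shows, for all $u$ and all test surfaces, that
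\begin{equation}\label{eq:alt}
Q\text{ curvilinear}\ \Longrightarrow\ P=0\text{, or }p\text{ is a simple punctual singularity}.
\end{equation}

The assertions of the theorem are conditions on stalks. The pairs $(u,p)$ where one of them fails form a constructible subset of $U\times X$. If this subset dominates $U$, it contains a variety \'etale over $U$. After a base change, it thus suffices to prove the assertions at $p=p(u)$ for general $u$, where $p:U\lr X$ is a morphism with $p(u)\in\Sing F_u$. Let $F=F_u$, and take the test surface given by Proposition \ref{pro:key}.

\noindent\textbf{Case 1.} $F$ has rank $r>0$. By Lemma \ref{lem:len}, $Q\neq0$ and
\begin{equation}\label{eq:main}
\delta(P)+\delta(Q)\leq
\begin{cases}e+3&\text{if $p$ is a punctual singularity,}\\ e+2&\text{otherwise.}\end{cases}
\end{equation}
If $Q$ is not curvilinear, then \eqref{eq:mu} and Lemma \ref{lem:def} give
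\[
\mu(F_p)\leq r+\delta(Q)-1+\delta(P),
\]
and both bounds follow. If $Q$ is curvilinear, we use \eqref{eq:alt}. Either $P=0$ and $\mu(F_p)\leq r+1$, or $p$ is a simple punctual singularity and $\mu(F_p)=r+2$.

Now let $e=0$, let $p$ be a punctual singularity, and put $M=F_p^{\vee\vee}/F_p$. The modules $P=\ker z$ and $Q=M/zM$ are non-zero, so each has deficit $\leq2$ by \eqref{eq:main}. By Lemma \ref{lem:def}, each is cyclic with one-dimensional socle. Since $\mu(M)=\mu(Q)$ and $M$ has the same socle as $P$, both $M$ and $Q$ are Gorenstein Artin rings. Hence $P\cong\Hom_\CC(Q,\CC)\cong Q$ and $2\delta(Q)\leq3$. So $Q$ is curvilinear, and $p$ is simple by \eqref{eq:alt}.

\noindent\textbf{Case 2.} $F$ has dimension one. Here $Q=0$ and $P=F_p/zF_p\neq0$, so $\delta(P)\leq e+2$. By Lemma \ref{lem:def}, both $\mu(F_p)=\mu(P)$ and $s(P)$ are at most $e+1$. If $e=0$, then $F_p\cong\cO_{X,p}/I$ for an ideal $I$. As $z$ is a non-zero-divisor on $F_p$, the ideal defining $P$ is $I/zI$. It has two generators by \eqref{eq:gen}, and hence so does $I$. \qed

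\subsection{Proof of Theorem \ref{thm:hilb}}
Since $\rH^1(\cO_X)=0$, the map $C\mapsto I_C$ identifies the Hilbert scheme of subschemes of dimension $\leq1$, as a scheme, with the moduli space of torsion-free sheaves of rank one and trivial determinant (\cite[Lemma B.5.6]{KPS18}). The punctual singularities of $I_C$ are the isolated points of $C$, and the simple ones are the reduced isolated points. So the inequality and assertion (1) are the case $r=1$ of Theorem \ref{thm:sheaf}.

For (2), let $e=0$, and let $\ord_p I_C$ be the largest $\nu$ with $I_{C,p}\subset\fm_p^\nu$. We have $Q=\cO_{C\cap S,p}$, so $\ord_pI_C\leq\delta(Q)$ by Lemma \ref{lem:def}(3). At a punctual singularity $\delta(P)\geq1$. Hence \eqref{eq:main} gives $\ord_pI_C\leq2$ at every point of the general member.

Suppose that the general member has infinitely many points with $\ord_pI_C=2$. Then the set of such pairs $(u,p)$ contains an irreducible variety $U'$ which is smooth of relative dimension one over $U$, and whose points $p$ are not isolated in $C_u$. Apply Proposition \ref{pro:key} to $U'$. Condition (a) holds by Lemma \ref{lem:len}, and a local vector field along the fibers of $U'\lr U$ gives condition (b). Thus $\delta(Q)\leq1$, a contradiction. \qed

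\begin{remark}
If $C$ is CM of dimension one at $p$, the bound is in fact quadratic. Here $P=0$, and $\mu=\mu(I_{C,p})$ equals $s(Q)+1$. The ideals of colength $n$ in $R$ with at least $\mu$ generators form a family of dimension $n-\binom{\mu}{2}$ (\cite[Section 2]{BCJ24}). So \eqref{eq:main} gives
\[
\dim T_{[C]}\Hilb(X)-\dim\cH\ \geq\ \binom{\mu}{2}-2 .
\]
\end{remark}

\section{Non-reduced components of Hilbert schemes}\label{sec:app}
In this section, we apply Theorem \ref{thm:hilb} to $\PP^3$ and $X_5$, and then discuss its hypotheses.

\subsection{Curves in $\PP^3$}
\begin{example}
The following irreducible components of $\Hilb(\PP^3)$ are generically non-reduced, because their general members violate (1) or (2) of Theorem \ref{thm:hilb}.
\begin{enumerate}
\item The components of Chen--Nollet \cite{CN12}, whose general member is a quadruple line with an embedded point.
\item The components of thick quadruple lines of Nollet--Schlesinger \cite{NS03}. These curves have embedding dimension three at every point.
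\item Nollet's components of triple lines of genus $g$ and type $(a,-2-3a-g)$, where $0<a<(-2-g)/3$ (\cite[Section 3]{Nol97}). These curves are not local complete intersections, as we recall below.
\end{enumerate}
\end{example}

\begin{remark}
Theorem \ref{thm:hilb} allows degree zero. In that case it says that only the smoothable component of $\Hilb^n(\PP^3)$ is generically reduced. Other components exist for large $n$ (\cite{Iar72}). For non-reduced components of Hilbert schemes of points in dimension four, see \cite{Jel24}.
\end{remark}

\subsection{Curves in $X_5$}
The lines $L\subset X_5$ are parametrized by $\PP^2$, at most three pass through any point, and $N_{L/X_5}$ is $\cO_L^{2}$ or $\cO_L(1)\oplus\cO_L(-1)$ (\cite{FN89}). By \cite{BF86}, a CM triple structure $C$ on $L$ is either $V(I_L^2)$, or it contains a canonical double line $D$ with
\[
I_L/I_D\cong\cO_L(a),\qquad I_D/I_C\cong\cO_L(2a+b),\qquad b\geq0 .
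\]
In the second case, $C$ is said to have \emph{type} $(a,b)$. Then $\chi(\cO_C)=3a+b+3$, and the multiplication map $w:\cO_L(2a)\lr\cO_L(2a+b)$ is non-zero. Near a zero of $w$, there are coordinates with $I_D=(x,y^2)$ and $I_C=(x^2,xy,y^2-wx)$. Thus $C$ is not a local complete intersection when $b\geq1$.

\begin{proposition}\label{pro:x5}
\begin{enumerate}
\item For $a,b\geq1$, the triple lines of type $(a,b)$ are dense in a generically non-reduced component of $\Hilb(X_5)$, of dimension $5a+2b+4$.
\item For every $d\geq14$, $\bH_d(X_5)$ has a generically non-reduced component whose general member is a CM-curve.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) The line $L$ has two parameters. The double line $D$ is given by a quotient $N^*_{L/X_5}\lr\cO_L(a)$, with $2a+1$ parameters. The bundle $I_D/I_LI_D$ is an extension of $\cO_L(-a)$ by $\cO_L(2a)$, so its quotients $\cO_L(2a+b)$ have $3a+2b+1$ parameters. Hence the family is irreducible of dimension
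\begin{equation}\label{eq:dim}
5a+2b+4=2\chi(\cO_C)-a-2 .
\end{equation}

Let $C'$ be the general member of a component containing this family. It is CM, and by semicontinuity
\[
h^1(\cO_{C'}(-m))\leq h^1(\cO_C(-m))=m-1\qquad(1\leq m\leq a+1).
\]
The same bound holds for every subcurve of $C'$. A reduced curve $\Gamma$ has
\[
h^1(\cO_\Gamma(-2))=2\deg\Gamma-\chi(\cO_\Gamma)\geq\deg\Gamma,
\]
so $C'_{\mathrm{red}}$ is a line. Since $V(I_L^2)$ has Euler characteristic $3$, the curve $C'$ has some type $(a',b')$. The bound for its double line at $m=a+1$ gives $a'\geq a$. By \eqref{eq:dim}, a larger value of $a'$ gives a smaller family, so $a'=a$. Thus our family is dense in a component, which is generically non-reduced by Theorem \ref{thm:hilb}.

(2) On a smooth hyperplane section of $X_5$, let $h$, $l$ and $f$ be the classes of a hyperplane section, a line and a conic. The classes $2h+l+jf$ ($j\geq0$) and $2h+jf$ ($j\geq1$) are base point free and big. They contain smooth connected curves of genus $\geq7$ and of all degrees $\geq11$. Take such a curve $\Gamma$ of degree $d-3$ and genus $g$, and a general triple line $C$ of type $(1,g-6)$. A general line misses $\Gamma$, and $\chi(\cO_C)=g$. So $\Gamma\sqcup C$ is a point of $\bH_d(X_5)$. By (1), each small deformation of it has a triple line of type $(1,g-6)$ as a connected component. Theorem \ref{thm:hilb} now applies to any component through this point.
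\end{proof}

\subsection{Sharpness}
The conclusion of Theorem \ref{thm:hilb} cannot be strengthened to say that $C$ is reduced: the double lines of genus $\leq-2$ in $\PP^3$ form generically reduced components (\cite{MDP96}, \cite[Section 1]{Nol97}). The converse of the theorem is false, since Mumford's non-reduced component consists generically of smooth curves. The hypotheses on $X$ are also needed.

\begin{example}\label{ex:sharp}
Let $X$ be the blow-up of $\PP^3$ at two points. Then $-K_X$ is big and globally generated. The strict transform $L$ of the line through the two points has conormal bundle $\cO_L(1)^2$. Let $C=V(I_L^2)$. Since $I_L^2/I_L^3\cong\cO_L(2)^3$, there is no non-zero map from $I_C$ to $\cO_L$ or to $I_L/I_L^2$. Thus $\Hom(I_C,\cO_C)=0$, and $[C]$ is a reduced isolated point of $\Hilb(X)$. However, $C$ is nowhere a local complete intersection.

In dimension four, $\Hilb^8(\PP^4)$ has a generically smooth component of non-smoothable schemes (\cite{IE78}). These are not local complete intersections. Adding a disjoint line gives an example of positive degree.
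\end{example}

\end{document}
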